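\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\At}{\mathbb{A}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Zb}{\mathcal{Z}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\MS}{\mathsf{Stab}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
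\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\dil}{dil}

\title[Descendant vertex functions and mirror symmetry]{Mirror symmetry for descendant vertex functions of finite and affine bow varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Botta and Dinkins proved that the vertex functions of a finite type $A$ bow variety and of its 3d mirror dual differ by the elliptic stable envelope. We extend their theorem to vertex functions with arbitrary descendants, in both finite and affine type $A$. The mirror of a descendant is the Macdonald difference operator with the same symbol, placed on the same D3 brane. More generally, any element of the spherical double affine Hecke algebra can be placed on each D3 brane, and mirror symmetry acts on these insertions by Cherednik's duality.

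The proof writes the vertex function as a trace. Computing this trace in a basis of Macdonald eigenfunctions gives the vertex function of the dual variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation from 3d mirror symmetry}

Three-dimensional mirror symmetry pairs symplectic varieties $X$ and $X^!$ so that the equivariant parameters of each are the K\"ahler parameters of the other. Aganagic and Okounkov \cite{AO} predicted that the $K$-theoretic quasimap counts of the two sides, called vertex functions, differ by the elliptic stable envelope. Botta and Dinkins \cite{BD} proved this for bow varieties of finite type $A$.

A quasimap count can be weighted by any symmetric Laurent polynomial in the Chern roots of the tautological bundles. Such a weight is called a \emph{descendant}. The theorem of \cite{BD} concerns the descendant $1$, and that paper leaves two questions open: what happens to other descendants, and what happens in affine type. We answer both.

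\subsection{Bow varieties and insertions}

Let $X$ be the bow variety of a circular brane diagram with $m$ NS5 branes and $n$ D5 branes. Finite type is the case in which some D3 brane has multiplicity zero. Other examples are the Hilbert schemes of points in $\C^2$ and all cyclic quiver varieties. We use Hanany--Witten transitions to put the diagram in the standard form of \S\ref{sec:standard}. The equivariant parameters $a_1,\dots,a_n,p$ and the K\"ahler parameters $z_1,\dots,z_m,\zeta$ are extended periodically:
\[
a_{j+n}=pa_j,\qquad z_{i+m}=\zeta z_i,\qquad u_j=a_j/a_{j+1},\qquad Q_i=z_i/z_{i+1}.
\]
There are two more parameters $t$ and $\hbar$, whose product $q$ is the weight of loop rotation. On the dual variety we use the parameters
\[
a^!=z,\quad p^!=\zeta,\quad z^!=a,\quad \zeta^!=p,\quad t^!=\hbar,\quad \hbar^!=t.
\]

Consider a D3 brane whose bundle has Chern roots $x=(x_1,\dots,x_N)$. A symmetric Laurent polynomial $\tau$ defines a multiplication operator $\tau(x)$ and a Macdonald difference operator $\tau(Y)$. These operators generate the spherical double affine Hecke algebra $\HH_N$. It has an anti-involution $\phi$ with
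\[
\phi(\tau(x))=\tau(Y),\qquad \phi(\tau(Y))=\tau(x).
\]
An \emph{insertion} $\sh$ is a choice of elements of these algebras on the D3 branes. Applying $\phi$ to each of them gives an insertion $\sh^!$ for $X^!$.

In \S\ref{sec:vertex} we define the vertex function $V_f[\sh]$ at a torus fixed point $f$. If $\sh$ consists of multiplication operators, it is the usual descendant vertex function. The difference operators add Hecke modifications of the tautological bundles.

\subsection{Main theorem}

Let $\cN_f$ be the sum of the weights of $T_f^\vee X$ that tend to zero as $u\to0$. Put
\[
\Phi(w)=\prod_{i\ge0}(1-wq^i),\qquad \Phi_f=\prod_{w\in \cN_f}\frac{\Phi(tw)}{\Phi(w)},\qquad \MS_{gf}=\frac{\Stab(f)|_g}{\Stab(g)|_g},
\]
where $\Stab$ is the elliptic stable envelope of $X$, normalized in \S\ref{sec:stab}.

\begin{theorem}\label{thm:main}
Let $X$ be a bow variety of finite or affine type $A$. For every insertion $\sh$ and every fixed point $f$,
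\[
\Phi^!_{f^!}\,V^!_{f^!}[\sh^!]=\sum_{g}\MS_{gf}\,\Phi_g\,V_g[\sh].
\]
This is an identity of meromorphic functions for small nonzero $u$ and $Q$.
\end{theorem}

For $\sh=1$ and $X$ of finite type, this is the main theorem of \cite{BD}, written in a different normalization. In general the same matrix $\MS$ serves for all insertions. For example, the descendant $\bigwedge^r$ of a tautological bundle is mirror to the $r$-th Macdonald operator on the corresponding D3 brane.

The difference operators can be eliminated if rational coefficients are allowed. Write $\C(a,z)$ for the field of rational functions in all equivariant and K\"ahler parameters.

\begin{corollary}\label{cor:desc}
The vectors $(V_g[\sh])_g$ span a $\C(a,z)$-vector space whose dimension is the number of fixed points, and descendants suffice to span it. Hence for every descendant $\tau$ of $X$ there is a descendant $\tau^\vee$ of $X^!$, with coefficients in $\C(a,z)$, such that for all $f$
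\[
\Phi^!_{f^!}\,V^!_{f^!}[\tau^\vee]=\sum_{g}\MS_{gf}\,\Phi_g\,V_g[\tau].
\]
\end{corollary}

\subsection{Connection with earlier work}

Without insertions, mirror symmetry of vertex functions was proved for hypertoric varieties in \cite{SZ}, for cotangent bundles of full flag varieties in \cite{D}, and for finite type bow varieties in \cite{BD}. The last proof uses \cite{D} and the mirror symmetry of stable envelopes from \cite{BR}. In affine type, Wuebben \cite{W} proved the case $\sh=1$, $X=\mathrm{Hilb}(\C^2)$ of the formal identity in Theorem \ref{thm:formal} below, using the quantum toroidal $R$-matrix. Our proof does not use these results.

Dinkins and Smirnov \cite{DS} found that Macdonald operators insert descendants on zero-dimensional quiver varieties of type $A$; see \cite{DJ} for type $D$. In cohomology, at the Calabi--Yau specialization, descendants are related to graded traces on the Coulomb branch in \cite{DKK}. For quiver varieties, the dimension statement for descendants in Corollary \ref{cor:desc} is a form of the rationality of the capped vertex \cite{Sm,Zhu}.

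In physics, descendants are Wilson lines, and their exchange with vortex lines was worked out by Assel and Gomis \cite{AG}. The idea of dualizing one five-brane at a time by moving a duality wall also comes from physics \cite{GW,HPS}. It was recently applied to circular quivers \cite{CHM} and to line defects \cite{Line}. Our change of basis plays the role of this wall. It is a variant of the asymptotically free eigenfunctions of Noumi and Shiraishi \cite{NS}. The pole cancellation in \S\ref{sec:stab} adapts an argument of Aganagic and Okounkov \cite{AO}; see also \cite{OkNA} for descendants.

\subsection{Strategy of the proof}

The localization formula for $V_f[\sh]$ is the trace of a product of infinite matrices, one for each brane. An NS5 brane gives a Cauchy kernel, and a D5 brane gives a specialization of variables. We show that $\phi$ exchanges the difference equations of these two operators. We then expand in $u$ and diagonalize the operators $\tau(Y)$ on every D3 brane. In the new basis, the difference equations force each matrix to be a multiple of the matrix of the dual brane. This gives the following identity, in which no stable envelope appears.

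\begin{theorem}\label{thm:formal}
For every $\sh$ and $f$, the expansions of $\Phi_fV_f[\sh]$ and $\Phi^!_{f^!}V^!_{f^!}[\sh^!]$ as formal Laurent series in $u$ and $Q$ are equal.
\end{theorem}

This double series need not converge. To finish, we show that the right side of Theorem \ref{thm:main} has a convergent Laurent expansion in $u$, with the same coefficients as the formal expansion of $\Phi_fV_f[\sh]$.

\subsection{Outline of the paper}

Section \ref{sec:bow} describes bow varieties and their fixed points. Section \ref{sec:local} proves mirror symmetry for a single five-brane, and \S\ref{sec:vertex} defines $V_f[\sh]$. Theorem \ref{thm:formal} is proved in \S\ref{sec:formal}. Stable envelopes enter in \S\ref{sec:stab}, and \S\ref{sec:mirror} completes the proofs. The appendix works out two examples.

\subsection{Further directions}

The insertion $\sh^!$ is explicit, but we do not have a closed formula for the rational coefficients of $\tau^\vee$. We also do not treat the cohomological limit asked about in \cite{BD}.

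\subsection{Conventions and notation}

We take $t,\hbar\in\C$ algebraically independent, with $|t|,|\hbar|<1$ and $q=t\hbar$. Theorem \ref{thm:main} extends to other values by analytic continuation. Our $\hbar$ is the inverse of the one in \cite{BD}. Put
\[
\theta(w)=\Phi(w)\Phi(q/w),\quad (w)_d=\frac{\Phi(w)}{\Phi(q^dw)},\quad \kappa(w)=\frac{\Phi(tw)}{\Phi(w)},\quad \br{w}_d=\frac{\kappa(q^dw)}{\kappa(w)}=\frac{(w)_d}{(tw)_d}.
\]
The functions $\Phi,\theta,\kappa$ are extended multiplicatively to virtual characters. We have
\begin{equation}\label{eq:flip}
\br{w}_d=t^{-d}\br{\hbar/w}_{-d}.
\end{equation}
The function $\br{w}_d$ is regular at every $w\in\hbar^{\Z}$, and at these points
\begin{equation}\label{eq:zeros}
\br{w}_d=0\iff (w=1,\ d>0)\ \text{ or }\ (w=\hbar,\ d<0).
\end{equation}
The symbol $c^{\deg x}$ denotes a function that is multiplied by $c$ when one of the variables $x_\alpha$ is multiplied by $q$. For a product $F$ of such symbols and of functions $\Phi^{\pm1}$, we write $F[\pi]=F(q^\pi x)/F(x)$, which is rational in $x$. Finally, $|\pi|=\sum\pi_\alpha$, and $\delta_I$ is the indicator vector of a set $I$.

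\section{Bow varieties}\label{sec:bow}

\subsection{Brane diagrams in standard form}\label{sec:standard}

A brane diagram is a circle with $m\ge1$ NS5 branes and $n\ge1$ D5 branes, and a nonnegative multiplicity on each arc between them. The arcs are the D3 branes. The associated bow variety $X$ is smooth, symplectic, and projective over an affine variety $X_0$ \cite{NT}. Let $\At$ be the torus with coordinates $a_1,\dots,a_n,p$, and let $\Tt=\At\times\C^\times_\hbar$.

The set $X^\At=X^\Tt$ is finite and is indexed by tie diagrams \cite{Nak,RS,GR}; a summary is in \cite[\S2]{LR}. On the universal cover of the circle, a tie diagram is a periodic set of segments, each joining an NS5 brane to a D5 brane, which cover every arc with the prescribed multiplicity. We assume that there is at least one, since otherwise our theorems are empty.

A Hanany--Witten transition exchanges an adjacent NS5 and D5 brane, and creates or deletes the tie between them. It preserves $X$ and the ambient quotient stack, and it takes descendants to descendants. By moving the NS5 branes far enough to the left, we reach a \emph{standard form}: the branes occur in the cyclic order
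\[
\Zb_m,\dots,\Zb_1,\Ab_1,\dots,\Ab_n,
\]
and every tie of every fixed point has its NS5 end on the left. Here the $\Zb_i$ are the NS5 branes and the $\Ab_j$ are the D5 branes. In finite type, this is the separated form.

The diagram of $X^!$ is obtained by exchanging the two types of five-branes. We read it from right to left, so that it is again in standard form. Reversing a diagram does not change its variety, by the normal form in \cite[Prop.~3.2]{NT}.

\subsection{The bow variety and its tangent space}

Let $\xi_i$ be the tautological bundle to the left of $\Zb_i$, and $\eta_j$ the one to the right of $\Ab_j$. The bundle between $\Zb_1$ and $\Ab_1$ is $\xi_0=\eta_0$, and the circle is closed by $\eta_n=p\,\xi_m$. Put $r_i=\rk\xi_{i-1}-\rk\xi_i$ and $c_j=\rk\eta_{j-1}-\rk\eta_j$. These integers are nonnegative.

The brane $\Zb_i$ carries maps $\mathsf C\in\Hom(\xi_{i-1},\xi_i)$ and $\mathsf D\in\hbar^{-1}\Hom(\xi_i,\xi_{i-1})$. The brane $\Ab_j$ carries maps
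\begin{gather*}
\mathsf A\in\Hom(\eta_j,\eta_{j-1}),\qquad \mathsf B\in\hbar^{-1}\End\eta_{j-1},\qquad \mathsf B'\in\hbar^{-1}\End\eta_j,\\
\mathsf a\in\Hom(a_j,\eta_{j-1}),\qquad \mathsf b\in\hbar^{-1}\Hom(\eta_j,a_j),
\end{gather*}
subject to $\mathsf{BA}-\mathsf{AB}'+\mathsf{ab}=0$ and to the open conditions (S1), (S2) of \cite{NT}. Since $c_j\ge0$, these conditions say that
\begin{equation}\label{eq:triangle}
(\mathsf A,\mathsf a,\mathsf{Ba},\dots,\mathsf B^{c_j-1}\mathsf a):\ \eta_j\oplus S_j\longrightarrow\eta_{j-1},\qquad S_j=a_j(1+\hbar+\dots+\hbar^{c_j-1}),
\end{equation}
is an isomorphism. The data at one D5 brane form an affine variety \cite{NT}.

On each D3 brane, the moment map equation identifies, up to sign, the endomorphisms supplied by its two neighbors. We denote this endomorphism by $\mathsf B$ as well. The variety $X$ is the GIT quotient of the space of solutions by the gauge group, with $\bigotimes_i\det\xi_i$ ample. Counting maps, equations and gauge transformations gives
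\begin{equation}\label{eq:tangent}
\begin{split}
TX={}&\sum_{i=1}^m\Big[\xi_i\xi_{i-1}^\vee+\hbar^{-1}\xi_{i-1}\xi_i^\vee-(1+\hbar^{-1})\xi_i\xi_i^\vee\Big]\\
&+\sum_{j=1}^n\Big[(1-\hbar^{-1})\eta_{j-1}\eta_j^\vee+\hbar^{-1}(\eta_j+a_j)\eta_j^\vee+\eta_{j-1}(a_j-\eta_{j-1})^\vee\Big].
\end{split}
\end{equation}
Substitute $\eta_{j-1}=\eta_j+S_j$. Bracket by bracket, and up to Laurent polynomials in $\hbar$ alone, we get
\begin{equation}\label{eq:pol}
T^\vee X=\cP+\hbar\cP^\vee,\qquad \cP=\sum_i(\xi_{i-1}-\xi_i)\xi_i^\vee+\sum_j(a_j-S_j)\eta_j^\vee.
\end{equation}

\subsection{Fixed points and their mirror symmetry}

On the universal cover, number the NS5 branes to the left of a lift of $\xi_0$ by $i=1,2,\dots$, and the D5 branes to its right by $j=1,2,\dots$. We identify a fixed point $f$ with the finite set of \emph{cells} $(i,j)$ for which these two branes are tied. We call $i$ the row and $j$ the column. For $i,j\ge1$, periodicity says that $(i+m,j)\in f$ if and only if $(i,j+n)\in f$. The dual point $f^!$ is the transpose of $f$. For $\alpha=(i,j)\in f$, put
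\begin{equation}\label{eq:xy}
x_\alpha=a_j\,\hbar^{\#\{i'>i\,:\,(i',j)\in f\}},\qquad y_\alpha=z_i\,t^{\#\{j'>j\,:\,(i,j')\in f\}}.
\end{equation}
Thus $x^!=y$. The fiber $\xi_s|_f$ has a basis indexed by the cells with $i>s$, and $\eta_s|_f$ has a basis indexed by the cells with $j>s$. The weights of the basis vectors are the $x_\alpha$. The cell $(i+m,j)$ of $\xi_m$ is identified with the cell $(i,j+n)$ of $\eta_n$.

In these bases $\mathsf C$ forgets a row, $\mathsf A$ is the inclusion, and $\mathsf b=0$. The maps $\mathsf B$ and $\mathsf D$ send the vector of weight $w$ to plus or minus the vector of weight $\hbar w$, and $\mathsf a$ picks the vector of weight $a_j$. A vector that is absent is read as zero.

\section{Mirror symmetry for a single five-brane}\label{sec:local}

\subsection{Macdonald operators}

Let $\Lambda_N$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_N$. Let $T_I$ multiply the variables $x_\alpha$, $\alpha\in I$, by $q$. For $s\in\{t,\hbar\}$, the commuting operators
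\[
e_r(Y)=s^{-\binom r2}\sum_{|I|=r}A_I(x)\,T_I^{-1},\qquad A_I(x)=\prod_{\alpha\in I,\ \beta\notin I}\frac{s^{-1}x_\alpha-x_\beta}{x_\alpha-x_\beta},
\]
define $\tau(Y)$ for all $\tau\in\Lambda_N$. Let $\HH_N$ be the algebra generated by all $\tau(x)$ and $\tau(Y)$. The coefficients of its elements lie in the ring
\[
\cO=\C[x_1^{\pm1},\dots,x_N^{\pm1}]\big[(x_\alpha-q^lx_\beta)^{-1}:\ \alpha\ne\beta,\ l\in\Z\big].
\]
The algebra $\HH_N$ contains the \emph{dressed operators} $\sum_I\chi(x_I;x_{I^c})A_IT_I^{-1}$, for all Laurent polynomials $\chi$ that are symmetric in each group of variables. Indeed, the commutator with the power sum $p_k(x)$ multiplies $\chi$ by $(1-q^{-k})p_k(x_I)$.

The two values of $s$ give isomorphic algebras. To see this, put
\[
\Gamma(x)=\prod_{\alpha<\beta}(t/\hbar)^{\deg x_\beta}\,\frac{\Phi(\hbar x_\alpha/x_\beta)}{\Phi(tx_\alpha/x_\beta)},\qquad\text{so that}\qquad \Gamma[-\delta_\alpha]=\prod_{\beta\ne\alpha}\frac{t^{-1}x_\alpha-x_\beta}{\hbar^{-1}x_\alpha-x_\beta}.
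\]
The ratios $\Gamma[\pi]$ do not depend on the order of the variables, and $h\mapsto\Gamma h\Gamma^{-1}$ takes $e_r(Y)$ for $s=t$ to $e_r(Y)$ for $s=\hbar$. We identify the two algebras and speak of the \emph{$t$-gauge} and the \emph{$\hbar$-gauge}. Unless stated otherwise, $X$ uses the $t$-gauge and $X^!$ the $\hbar$-gauge.

We recall some facts from \cite[VI.4, VI.6]{Mac}. For $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\Z^N$, let $P_\lambda(x;q,s)$ be the Macdonald polynomial. Put $x_\lambda=(q^{-\lambda_\alpha}s^{\alpha-N})_\alpha$ and $\bP_\lambda=P_\lambda/P_\lambda(x_0)$. Then
\begin{gather}
\tau(Y)\bP_\lambda=\tau(x_\lambda)\bP_\lambda,\qquad \bP_\lambda(x_\mu)=\bP_\mu(x_\lambda),\label{eq:duality}\\
P_\lambda(x_0)=\prod_\alpha s^{(\alpha-N)\lambda_\alpha}\prod_{\beta<\alpha}\frac{(s^{\alpha-\beta+1})_{\lambda_\beta-\lambda_\alpha}}{(s^{\alpha-\beta})_{\lambda_\beta-\lambda_\alpha}}.\label{eq:eval}
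\end{gather}
By \eqref{eq:duality}, the form $(\tau,\tau')=(\tau(Y)\tau')(x_0)$ on $\Lambda_N$ is symmetric and nondegenerate. Taking adjoints for this form defines Cherednik's anti-involution $\phi$ \cite{Ch}.

Write $(hF)(x_\lambda)=\sum_\nu h(\lambda,\nu)F(x_\nu)$. Only decreasing $\nu$ occur, because of the zeros of $A_I$. Since $(\bP_\lambda,F)=F(x_\lambda)$, we obtain the Pieri rule
\begin{equation}\label{eq:pieri}
h\,\bP_\lambda=\sum_\nu\phi(h)(\lambda,\nu)\,\bP_\nu .
\end{equation}

\subsection{The five-brane operators}

Let $N=M+k$ with $k\ge0$. The \emph{NS5 operator} $C_z$ takes functions of $M$ variables $x'$ to functions of $N$ variables $x$. In the $t$-gauge it has the kernel $K_z(x,x')\Delta(x')$, where
\[
K_z=(zt^{k-1})^{-\deg x}(z/t)^{\deg x'}\prod_{\alpha,\beta}\kappa(x_\alpha/x'_\beta),\qquad \Delta=\prod_{\alpha\ne\beta}\kappa(x'_\alpha/x'_\beta)^{-1}.
\]
Let $h'^*$ be the formal adjoint of $h'\in\HH_M$ for the weight $\Delta$. It lies in $\HH_M$, since $\tau(Y)^*=\tau(t^{1-M}Y^{-1})$. For a finite sum with $h\in\HH_N$ and $h'\in\HH_M$, we say that $\sum hC_zh'=0$ is a \emph{relation} if $\sum h\,h'^*K_z=0$. Here $h$ acts on $x$ and $h'^*$ acts on $x'$.

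The \emph{D5 operator} $R_a$ takes functions of $N$ variables to functions of $M$ variables. Put $S=\{a,a\hbar,\dots,a\hbar^{k-1}\}$. In the two gauges, which are related by $\Gamma$, it is given by
\begin{equation}\label{eq:R}
(R_aF)(x)=F(x\cup S)\cdot
\begin{cases}
t^{k\deg x}\,\kappa\big((a-S)x^\vee\big)&\text{in the $t$-gauge,}\\[1mm]
\hbar^{k\deg x}\prod_\alpha\Phi(ta/x_\alpha)/\Phi(\hbar^ka/x_\alpha)&\text{in the $\hbar$-gauge.}
\end{cases}
\end{equation}
We say that $\sum h'R_ah=0$ is a relation if, in the $\hbar$-gauge, the coefficient of $F(q^\gamma(x\cup S))$ in $(\sum h'R_ahF)(x)$ vanishes identically for every $\gamma\in\Z^N$.

\begin{proposition}\label{prop:local}
The equation $\sum hC_zh'=0$ is a relation if and only if $\sum\phi(h')R^!_z\phi(h)=0$ is a relation.
\end{proposition}

\begin{proof}
Both statements are in the $t$-gauge. Let $C^\circ:\Lambda_M\to\Lambda_N$ be integration over the unit torus against $\prod\kappa(x_\alpha/x'_\beta)\Delta(x')$, for $|x_\alpha|<1$, normalized by $C^\circ1=1$. The pairing on $\Lambda_M$ defined by $\Delta$ is nondegenerate, and $h'^*$ is the adjoint of $h'$ for it \cite[VI.9]{Mac}. So the relations of this kernel are exactly the identities $\sum hC^\circ h'=0$ on $\Lambda_M$.

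The Cauchy identity, the norm formula \cite[VI.9, Ex.~1]{Mac} and \eqref{eq:eval} give
\[
C^\circ\bP_\nu=g(\nu)\,\bP_{(\nu,0^k)},\qquad g(\nu)=t^{-k|\nu|}\prod_{\beta=1}^M\frac{(t^{N+1-\beta})_{\nu_\beta}}{(qt^{M-\beta})_{\nu_\beta}}.
\]
Here $g(\nu)=0$ if $\nu_M<0$. Define
\[
(R^\circ F)(y)=t^{k\deg y}\prod_\beta\frac{\Phi(q/y_\beta)}{\Phi(t^{k+1}/y_\beta)}\;F\big(t^{-k}y\cup\{t^{1-k},\dots,1\}\big).
\]
Up to a nonzero constant, $(R^\circ F)(x_\nu)=g(\nu)F(x_{(\nu,0^k)})$. By \eqref{eq:pieri}, the coefficient of $\bP_\lambda$ in $\sum hC^\circ h'\bP_\nu$ is therefore the coefficient of $F(x_\lambda)$ in $(\sum\phi(h')R^\circ\phi(h)F)(x_\nu)$, up to the same constant. All coefficients in the latter expression are regular at the points $x_\nu$. The points $x_\nu$ with $g(\nu)\ne0$ are Zariski dense. This proves the proposition for the pair $C^\circ,R^\circ$.

Put $(\dil_cF)(y)=F(cy)$. We have $\tau(Y)c^{-\deg}=c^{-\deg}\tau(cY)$ and $\dil_c\tau(y)=\tau(cy)\dil_c$, so $\phi$ exchanges the corresponding automorphisms. The proposition now follows from
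\[
C_z=(zt^{k-1})^{-\deg}\,C^\circ\,(t/z)^{-\deg},\qquad R^!_z=\dil_{t/z}\,R^\circ\,\dil_{zt^{k-1}},
\]
which hold up to constants.
\end{proof}

For example, specialization of variables is compatible with multiplication by $\tau$. The mirror of this relation is
\begin{equation}\label{eq:spectrum}
\tau(Y)\,C_z=C_z\,\tau\big(Y\cup\{z,zt,\dots,zt^{k-1}\}\big).
\end{equation}

\section{Vertex functions with insertions}\label{sec:vertex}

\subsection{Matrices at a fixed point}

Fix $f$ and a D3 brane, with the weights $x_\alpha$ of \eqref{eq:xy}. Call an integer vector $\pi=(\pi_\alpha)$ \emph{dominant} if $\pi_\alpha\ge\pi_\beta$ whenever $x_\alpha=\hbar x_\beta$. For dominant $\pi$, the ratios $\Delta[\pi]$ and $\Gamma[\pi]$ are finite and nonzero. We define matrices whose output index $\pi$ and input index $\pi'$ are dominant.
\begin{itemize}
\item For $h\in\HH_N$, the entry $h(\pi,\pi')$ is the coefficient of $F(q^{\pi'}x)$ in $(hF)(q^\pi x)$.
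\item The matrix $C_i$, from $\xi_i$ to $\xi_{i-1}$, has entries $K_{z_i}[\pi,\pi']\,\Delta[\pi']$.
\item The matrix $R_j$, from $\eta_{j-1}$ to $\eta_j$, is supported on $\pi'=(0,\pi)$, where $0$ is placed on column $j$. Its entry there is $\varrho[\pi]$, where $\varrho$ is the factor in \eqref{eq:R} for $R_{a_j}$.
\item The matrix $J$, from $\eta_n$ to $\xi_m$, is diagonal with entries $\zeta^{-|\pi|}$.
\end{itemize}
By \eqref{eq:zeros}, the ratio $K_{z_i}[\pi,\pi']$ is finite for all integer vectors $\pi,\pi'$. It is nonzero exactly when they \emph{interlace}, which means
\[
\pi_1\le\pi'_1\le\pi_2\le\pi'_2\le\cdots
\]
in each column, with the cells listed by increasing power of $\hbar$. Interlacing vectors are dominant.

\begin{lemma}\label{lem:lattice}
The matrices $h(\pi,\pi')$ represent $\HH_N$. The matrices $C_i$ and $R_j$ satisfy all relations of $C_{z_i}$ and $R_{a_j}$.
\end{lemma}

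\begin{proof}
Elements of $\cO$ are regular at all points $q^\pi x$. In the $\hbar$-gauge, $A_I(q^\pi x)=0$ if $\pi$ is dominant and $\pi-\delta_I$ is not. So the values of $hF$ at dominant points depend only on the values of $F$ at dominant points. After conjugation by $\Gamma[\pi]$, this proves the claims about $\HH_N$ and $R_j$.

Since $K[\sigma,\sigma']$ vanishes unless both arguments are dominant, a relation of $C_{z_i}$ specializes to
\[
\sum\ \sum_{\sigma,\sigma'\text{ dominant}}h(\pi,\sigma)\,h'^*(\pi',\sigma')\,K[\sigma,\sigma']=0.
\]
Now use $\Delta[\pi']\,h'^*(\pi',\sigma')=\Delta[\sigma']\,h'(\sigma',\pi')$.
\end{proof}

\subsection{The vertex function as a trace}\label{sec:trace}

\begin{definition}
An insertion is a linear combination of tensors $\sh=(h_0,h_1,\dots,h_m;h'_1,\dots,h'_n)$, with $h_i\in\HH_{\rk\xi_i}$ and $h'_j\in\HH_{\rk\eta_j}$. Its vertex function and its mirror are
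\begin{align}
V_f[\sh]&=\Tr\big(h_0\,C_1h_1\cdots C_mh_m\;J\;h'_nR_n\cdots h'_1R_1\big),\label{eq:V}\\
\sh^!&=\big(\phi(h_0),\phi(h'_1),\dots,\phi(h'_n);\ \phi(h_1),\dots,\phi(h_m)\big).\notag
\end{align}
\end{definition}

By linearity we may assume that each $h_i$ and $h'_j$ is a word in letters $\tau(x)$ and in the \emph{$Y$-letters} $e_r(Y)$ and $e_N(Y)^{-1}$. The $Y$-letters cut the D3 branes into pieces, which we call \emph{sites}. A \emph{path} $\pi$ is a choice of a dominant vector at each site for which the entries of all the $C_i$, the $R_j$ and the $Y$-letters are nonzero. The trace is a sum over paths.

We record its convergence properties. Start at $R_j$, where column $j$ has $\pi=0$, and follow this column against the direction of the operators. Interlacing shows that all entries of all paths are bounded below. Let $d_i=|\pi|$ at the input of $C_i$, and put $\|\pi\|=\sum d_i$. Then all entries of the path are $O(\|\pi\|)$, and the number of paths grows polynomially in $\|\pi\|$.

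The term of a path is $Q^d$, times a monomial in $z$ from a finite set, times a rational function of $a$. Apart from the letters $\tau(x)$ and powers of $t$, this function is a product of $O(\|\pi\|)$ factors
\begin{equation}\label{eq:factors}
\frac{1-c\,q^kw}{1-c'q^kw},\qquad k=O(\|\pi\|),\quad w=a_j/a_{j'}.
\end{equation}
Here $j,j'$ are bounded, and $c,c'$ run over a finite set of monomials in $t,\hbar$. Each $k$ occurs a bounded number of times, and the factor tends to $1$ or $c/c'$ as $k\to\pm\infty$. Hence $V_f[\sh]$ converges for small nonzero $Q$ to a meromorphic function of $a\in\At$. Its poles lie among those of \eqref{eq:factors}.

\subsection{Quasimaps and Hecke modifications}\label{sec:geom}

Let $v$ be a variable of weight $q^{-1}$. At a site with vector space $W$ and basis $(w_\alpha)$, a vector $\pi$ defines the lattice $L=\bigoplus v^{-\pi_\alpha}\C[[v]]w_\alpha\subset W((v))$. The weights $x_\alpha$ are distinct, so these are all the $\Tt$-invariant lattices. Paths correspond exactly to the collections of such lattices with the following properties.
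\begin{enumerate}
\item[(a)] The maps of each five-brane preserve the adjacent lattices, and \eqref{eq:triangle} is an isomorphism of lattices.
\item[(b)] At a letter $e_r(Y)$ we have $vL_\out\subset L_\ins\subset L_\out$ and $\dim L_\out/L_\ins=r$. At $e_N(Y)^{-1}$ we have $vL_\ins=L_\out$. In both cases $\mathsf B$ preserves the two lattices.
\end{enumerate}
Indeed, invariance under $\mathsf B$ is dominance, invariance under $\mathsf C,\mathsf D$ is interlacing, and the condition on \eqref{eq:triangle} is $\pi_\ins=(0,\pi_\out)$. Also $A_I(q^\pi x)\ne0$ in the $t$-gauge for dominant $\pi$.

Define a character $\cT_\pi$ as a sum of local terms. A five-brane contributes its bracket in \eqref{eq:tangent}, evaluated at the weights $q^\pi x$ of the adjacent sites and divided by $1-q^{-1}$. A $Y$-letter, with $\mathfrak p=\End L_\out\cap\End L_\ins$, contributes
\[
\End(L_\out)/\mathfrak p-\hbar^{-1}\End(L_\ins)/\mathfrak p=\sum_{\alpha\in I,\ \beta\notin I}\Big(\frac{x_\alpha}{x_\beta}-t\,\frac{x_\beta}{x_\alpha}\Big),
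\]
evaluated at $q^{\pi_\out}x$. Let $\vartheta$ be the product of $\theta(t\cP)$ and of all the factors $c^{\deg}$ in the $C_i$, the $R_j$ and $J$. In the ratio $\vartheta[\pi]$, each factor is evaluated at the sites adjacent to its operator; this ratio is a monomial. Put $\Eu(\sum w)=\prod(1-w^{-1})$. From $\kappa(w)=\theta(tw)/(\Phi(w)\Phi(\hbar/w))$ and \eqref{eq:pol}, the term of $\pi$ in \eqref{eq:V} is
\begin{equation}\label{eq:weight}
\tau_\pi\;\vartheta[\pi]\;\frac{\Phi(T_f^\vee X)}{\Eu(\cT_\pi)}.
\end{equation}
Here $\tau_\pi$ is the product of the letters $\tau(x)$, of a constant, and of the monomials $\prod_{\alpha\in I,\beta\notin I}x_\beta/x_\alpha$ of the $Y$-letters, all evaluated along the path.

Suppose that there are no $Y$-letters, so that $\sh$ is a descendant $\tau$. Then the paths are the torus fixed quasimaps with value $f$ at infinity, and $\cT_\pi-\cT_0=T^{\mathrm{vir}}-T_fX$. The factor $\vartheta[\pi]$ accounts for the degree and for the symmetrization of the virtual structure sheaf. Explicitly,
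\[
V_f[\tau]=\sum_\pi\tau(q^\pi x)\ \kappa(\cP)[\pi]\ \big(t^{\sum c_j-r_1}Q_m\big)^{d_m}\prod_{i<m}\big(t^{-r_{i+1}}Q_i\big)^{d_i}.
\]
This is the localization formula for the descendant vertex function of \cite{OkLec,BD}, after each K\"ahler variable is rescaled by a sign and a monomial in $q^{1/2}$ and $\hbar^{1/2}$.

\section{A change of basis in the trace}\label{sec:formal}

In this section we prove Theorem \ref{thm:formal}. Put $\KK=\C[z_1^{\pm1}][[Q]][Q_1^{-1},\dots,Q_m^{-1}]$. We work with Laurent series in $u$ over $\KK[a_1^{\pm1}]$. We conjugate all matrices of $X$ into the $\hbar$-gauge, which does not change the trace. Macdonald polynomials now have $s=\hbar$.

\subsection{Expansion in columns}

Write $\alpha\prec\beta$ if the cell $\alpha$ lies in an earlier column than $\beta$. Then $x_\alpha/x_\beta$ is \emph{small}, meaning a constant times a nonconstant monomial in $u$. On a given D3 brane, let $l_j$, $l_{<j}$ and $l_{>j}$ count the cells in, before and after column $j$. A superscript $j$ denotes the part of a vector in column $j$.

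Order the variables in $\Gamma$ compatibly with $\prec$, and apply \eqref{eq:flip} whenever $1/w$ is small. The factors of $C_i$ or $R_j$ that couple different columns then become powers of $t$ and $\hbar$ times a ratio $\Omega[\,\cdot\,]$. Here $\Omega$ is a finite product of functions $\Phi^{\pm1}$ with small arguments. We multiply each of these matrices by the value of its $\Omega$ at $\pi=\pi'=0$. The contributions of $\Gamma$ cancel around the circle, so by \eqref{eq:pol} the product of these values is $\kappa(\cN_f)=\Phi_f$. \emph{From now on the trace is $\Phi_fV_f[\sh]$.}

For $R_j$ the result is the second line of \eqref{eq:R}. For $C_i$, let $l$ refer to the output and $l'$ to the input. An output variable in column $j$ acquires the factor $t^{-l'_{<j}}(t/\hbar)^{l_{<j}}$ per unit of $\pi$, from $K$ and $\Gamma$. An input variable acquires $t^{l_{>j}}\,t^{l'_{<j}-l'_{>j}}(\hbar/t)^{l'_{<j}}$, from $K$, $\Delta$ and $\Gamma^{-1}$. Hence
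\begin{equation}\label{eq:Ccolumns}
C_i(\pi,\pi')=\Omega(q^\pi x,q^{\pi'}x')\prod_j\hbar^{-l_{<j}|\pi^j|}\,C_{z(j)}(\pi^j,\pi'^j)\,\hbar^{l'_{<j}|\pi'^j|},\qquad z(j)=z_it^{l_{>j}-l'_{>j}}.
\end{equation}
Here $C_{z(j)}$ is the NS5 matrix of a single column. If $(i,j)\in f$, then $z(j)=y_{(i,j)}$.

Expand $\Omega$ in $u$, and likewise the factors of $A_I$ that couple different columns. Every matrix becomes a Laurent series in $u$ whose coefficients are finite sums of tensor products of one-column operators. The coefficients of $\Omega$ are symmetric polynomials in each column, and those of $e_r(Y)$ are dressed operators. So both lie in the algebras $\HH_{l_j}$.

\subsection{A single column}

Let $\HH_l$ act on functions of $\pi_1\le\dots\le\pi_l$, with $x=(1,\hbar,\dots,\hbar^{l-1})$. Then $q^\pi x=\hbar^{l-1}x_{-\pi}$. For $y=(y_1,\dots,y_l)$, put $\bb_y(\pi)=\bP_{-\pi}(y)$.

\begin{lemma}\label{lem:column}
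\begin{enumerate}
\item We have $\tau(Y)\bb_y=\tau(y)\bb_y$. Every joint eigenfunction with these eigenvalues is a multiple of $\bb_y$.
\item For homogeneous $\tau$, the function $\tau(x)\bb_y$ is a finite combination of the $\bb_{q^\gamma y}$ with $|\gamma|=-\deg\tau$. The coefficients lie in $\cO$ as functions of $y$.
\item Suppose that each $z/y_\alpha$ is a constant times a nonconstant monomial in $Q$. Then $C_z\bb_y$ converges in $\KK$. It is a multiple of $\bb_y$ if $k=0$, and of $\bb_{y\cup z}$ if $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalue equation is \eqref{eq:pieri} for $h=\tau(x)$. The case $\lambda=0$ of the same rule shows that $(\bP_{-\pi}(Y)F)(0)=F(\pi)$ for any function $F$. So an eigenfunction equals $F(0)\bb_y$. Part (2) is the first equation of \eqref{eq:duality}, in the variables $y$.

In (3) the sum is finite if $k=1$. If $k=0$, only $\pi'_l$ is unbounded, and it tends to $+\infty$. The monomials of $z^{|\pi'|}\bP_{-\pi'}(y)$ are products of powers of the $z/y_\alpha$, with exponents at least $\pi'_1$ and with sum $|\pi'|$. So the series converges. Now apply \eqref{eq:spectrum} and part (1).
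\end{proof}

On a D3 brane with several columns, for an arbitrary integer vector $\mu=(\mu_\alpha)$, put
\[
b_\mu(\pi)=\prod_j\hbar^{-l_{<j}|\pi^j|}\,\bb_{q^{\mu^j}y^j}(\pi^j),\qquad a^\mu=\prod_ja_j^{|\mu^j|}.
\]
Here the $y_\alpha$ are either independent variables or the values \eqref{eq:xy}. The denominators of $\cO$ are invertible in $\KK$ at these values. In both cases the tuples $q^\mu y$ are distinct up to permutation, so the $b_\mu$ are linearly independent. Directly from the definitions,
\[
\tau(Y)b_\mu=\tau(q^\mu y)b_\mu+O(u),\qquad R_jb_\mu=b_{\bar\mu}+O(u),
\]
where $\bar\mu$ omits column $j$. For the values \eqref{eq:xy}, we also have $Jb_\mu=b_\mu$, and Lemma \ref{lem:column}(3) applies to every factor of \eqref{eq:Ccolumns}.

Thus every operator takes $b_\mu$ to a series in $u$ whose coefficients are finite combinations of vectors $b_{\mu'}$. For insertions and for $R_j$, this holds for independent $y$, with coefficients in $\cO$. Extend $\mu$ and $\mu'$ by zero to absent cells. Lemma \ref{lem:column}(2) gives two properties.
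\begin{itemize}
\item \emph{Boundedness.} At each order in $u$, the differences $\mu'_\alpha-\mu_\alpha$ on the output cells are bounded independently of $\mu$.
\item \emph{Homogeneity.} For an insertion or for $C_i$, the coefficient of $b_{\mu'}$ is $a^{\mu-\mu'}$ times a quantity independent of $a$. For $R_j$ there is an additional factor $a_j^{|\mu'|-|\mu|}$.
\end{itemize}

\subsection{The eigenbasis}

In this subsection and the next, the $y_\alpha$ are independent. Put
\[
\varepsilon(\mu)=\prod_j\big(a_j\hbar^{l_j+l_{<j}-1}\big)^{|\mu^j|}\prod_{\alpha\prec\beta}\frac{(\hbar y_\alpha/y_\beta)_{\mu_\alpha-\mu_\beta}}{(y_\alpha/y_\beta)_{\mu_\alpha-\mu_\beta}}.
\]
Let $h(\mu,\nu)$ denote the coefficient of $F(q^\nu y)$ in $(hF)(q^\mu y)$.

\begin{lemma}\label{lem:eigen}
There are series
\[
\psi_\mu=b_\mu+\sum_{\gamma\ne0,\ |\gamma|=0}U_\gamma(q^\mu y)\,a^{-\gamma}\,b_{\mu+\gamma}=b_\mu+O(u),\qquad U_\gamma\in\cO,
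\]
with finitely many terms at each order in $u$, such that $\tilde\psi_\mu=\psi_\mu/\varepsilon(\mu)$ satisfies
\begin{equation}\label{eq:wall}
h\,\tilde\psi_\mu=\sum_\nu\phi(h)(\mu,\nu)\,\tilde\psi_\nu\qquad(h\in\HH_N).
\end{equation}
\end{lemma}

\begin{proof}
Solve $e_1(Y)\psi_0=e_1(y)\psi_0$ order by order in $u$. This requires division by $e_1(y)-e_1(q^\gamma y)$ and gives rational functions $U_\gamma$.

Fix an order in $u$. To this order, \eqref{eq:wall} is a finite set of identities between rational functions of $y$. List the cells with the last column first. By Zariski density, it suffices to check these identities at $y=x_\lambda$, for $\lambda$ with large gaps between consecutive parts. There \eqref{eq:duality} gives
\[
b_\mu(\pi)=\prod_j(a_j\hbar^{l_j-1})^{-|\lambda^j-\mu^j|}\ \bP_{\lambda^j-\mu^j}(q^{\pi^j}x^j)
\]
for all the $\mu$ involved. The polynomial $P_\lambda(x)$ equals $\prod_jP_{\lambda^j}(x^j)$ plus terms of higher order in $u$. It satisfies the same recursion as $\psi_0$. The solution is unique, because the numbers $e_1(x_\nu)$, $\nu\in\Z^N$, are distinct. So to the given order $\psi_\mu$ is proportional to $P_{\lambda-\mu}(q^\pi x)$. Comparing leading terms by \eqref{eq:eval} shows that $\tilde\psi_\mu$ is $\bP_{\lambda-\mu}(q^\pi x)$ times a factor independent of $\mu$. Now \eqref{eq:wall} is the Pieri rule \eqref{eq:pieri}.

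In particular $\tau(Y)\psi_0=\tau(y)\psi_0$ for all $\tau$. By induction on the order, $(\tau(y)-\tau(q^\gamma y))U_\gamma\in\cO$ for all $\tau$. These differences generate the unit ideal of $\cO$. Indeed, if $q^\gamma y$ is a permutation of $y$ and $\gamma\ne0$, then $y_\alpha/y_\beta\in q^\Z$ for some $\alpha\ne\beta$. Hence $U_\gamma\in\cO$.
\end{proof}

Boundedness and homogeneity persist in the basis $\psi_\mu$. So does the fact that the entries of insertions and of $R_j$ lie in $\cO[a^{\pm1}]$.

\subsection{D5 branes in the eigenbasis}

\begin{lemma}\label{lem:D5}
Let $y'$ be $y$ with column $j$ omitted. Then
\[
R_j\tilde\psi_\mu=\sum_{\mu'}K^!_{a_j}[\mu,\mu']\,\Delta^![\mu']\ \tilde\psi_{\mu'},
\]
where the ratios are evaluated at $(y,y')$.
\end{lemma}

\begin{proof}
Write the coefficient of $\tilde\psi_{\mu'}$ as $F(\mu,\mu')\Delta^![\mu']$. The kernel $K^!_{a_j}(y,y')$ is killed by the operators
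\begin{align*}
E_\alpha&=\prod_\beta\Big(1-\frac{y_\alpha}{qy'_\beta}\Big)T_\alpha^{-1}-a_j\hbar^{c_j-1}\prod_\beta\Big(1-\frac{\hbar y_\alpha}{qy'_\beta}\Big),\\
E'_\beta&=\prod_\alpha\Big(1-\frac{\hbar y_\alpha}{y'_\beta}\Big)(T'_\beta)^{-1}-\frac{\hbar}{a_j}\prod_\alpha\Big(1-\frac{y_\alpha}{y'_\beta}\Big).
\end{align*}
For every $k$, the sums $\sum_\alpha y_\alpha^kA_\alpha(y)E_\alpha$ and $\sum_\beta(y'_\beta)^kA_\beta(y')E'_\beta$ lie in $\HH_N\otimes\HH_M$: they consist of dressed operators and symmetric Laurent polynomials. So they define relations of $C^!_{a_j}$. By Proposition \ref{prop:local} (with $t$ and $\hbar$ exchanged), Lemma \ref{lem:lattice} and \eqref{eq:wall}, these sums kill $F$. The $q^{\mu_\alpha}y_\alpha$ are distinct and the $A_\alpha$ are nonzero. Varying $k$, we conclude that each $E_\alpha$ and each $E'_\beta$ kills $F$.

The coefficient of the shift in $E'_\beta$ never vanishes. So $F$ is determined by its values on the region where $\mu'_\beta\ge\mu_\beta$ for all $\beta$. This region is connected by unit steps, and along each such step the equation has two nonzero coefficients. Hence $F=F(0,0)\,K^!_{a_j}[\mu,\mu']$. Finally, $F(0,0)=1+O(u)$ is independent of $a$ by homogeneity, so it equals $1$.
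\end{proof}

\subsection{NS5 branes in the eigenbasis}

Now give $y$ the values \eqref{eq:xy}. Call a pair of cells $(\alpha,\beta)$ \emph{adjacent} if $y_\alpha=ty_\beta$. Such cells lie in one row, and $\alpha\prec\beta$. A vector $\mu$ is dominant for $X^!$ when $\mu_\alpha\ge\mu_\beta$ for all adjacent pairs. In that case $\varepsilon(\mu)$ is finite and nonzero.

\begin{lemma}\label{lem:dominant}
Let $(\alpha,\beta)$ be adjacent and $\mu_\alpha\ge\mu_\beta$. Suppose that $\psi_{\mu'}$ occurs in $h\psi_\mu$, or that it occurs in $R_j\psi_\mu$ and neither cell is in column $j$. Then $\mu'_\alpha\ge\mu'_\beta$.
\end{lemma}

\begin{proof}
Assume that $\mu'_\alpha<\mu'_\beta$. For independent $y$, the coefficient of $\psi_{\mu'}$ lies in $\cO[a^{\pm1}]$. So it suffices to show that it vanishes at the generic point of the hypersurface $y_\alpha=ty_\beta$. At this point $\varepsilon(\mu)$ is regular and $\varepsilon(\mu')$ has a simple pole.

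For $h$, the coefficient is $\varepsilon(\mu)\,\phi(h)(\mu,\mu')/\varepsilon(\mu')$, which therefore vanishes. For $R_j$, it is
\[
\varepsilon(\mu)\cdot K^!_{a_j}[\mu,\mu']\cdot\Delta^![\mu']/\varepsilon(\mu').
\]
The last quotient is regular. By the mirror of \eqref{eq:zeros}, the middle factor is regular, and it vanishes unless $\mu'_\beta\le\mu_\alpha\le\mu'_\alpha$. These inequalities contradict our assumption.
\end{proof}

So for dominant $\mu$, formula \eqref{eq:wall} and Lemma \ref{lem:D5} remain true, with sums over dominant vectors. Their coefficients are the matrices $\phi(h)$ and $C^!_j$ of $X^!$ at $f^!$. Moreover $J\psi_\mu=\psi_\mu$, and therefore $J\tilde\psi_\mu=p^{-|\mu|}\tilde\psi_\mu$. This is the matrix $J^!$.

\begin{lemma}\label{lem:NS5}
For every $\mu$, the vector $C_i\psi_\mu$ is a multiple of $\psi_{(0,\mu)}$, where $0$ is placed on row $i$. There is $\omega_i\in\KK$ such that, for dominant $\mu$,
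\[
C_i\tilde\psi_\mu=\omega_i\,R^!_i\big(\mu,(0,\mu)\big)\,\tilde\psi_{(0,\mu)}.
\]
\end{lemma}

\begin{proof}
The values of $y$ on row $i$ are $z_i,z_it,\dots,z_it^{r_i-1}$. The $\psi_\nu$ have distinct joint eigenvalues, so \eqref{eq:spectrum} gives the first claim.

Write $C_i\tilde\psi_\mu=F(\mu)\tilde\psi_{(0,\mu)}$ for dominant $\mu$. Put $D_\chi=\sum_\alpha\chi(y_\alpha)A_\alpha T_\alpha^{-1}$, and let
\[
\chi(w)=\prod_{l=0}^{r_i}(w-z_it^l),\qquad \chi'(w)=\chi(w)\,\frac{w-\hbar z_i}{w-z_i}.
\]
Then $R^!_{z_i}D_\chi=D_{\chi'}R^!_{z_i}$ is a relation. To check this, use the mirror of the second line of \eqref{eq:R}. The terms that shift a specialized variable are killed by $\chi$. A shift of a free variable $w$ acquires the factor $t^{-r_i}(w-z_it^{r_i})/(w-z_i)$ on the left, and the factor $t^{-r_i}(w-z_it^{r_i})/(w-\hbar z_i)$ on the right.

By Proposition \ref{prop:local}, Lemma \ref{lem:lattice} and \eqref{eq:wall}, the matrix $F$ satisfies the same relation. Thus
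\[
F(\mu)\,D_\chi\big((0,\mu),(0,\mu-\delta_\alpha)\big)=D_{\chi'}(\mu,\mu-\delta_\alpha)\,F(\mu-\delta_\alpha)
\]
whenever $\mu$ and $\mu-\delta_\alpha$ are dominant. Both coefficients are nonzero, and such steps connect all dominant vectors. The entries of $R^!_i$ satisfy this recursion too, so $F=F(0)R^!_i$. By homogeneity, $\omega_i=F(0)$ is independent of $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formal}}

\textbf{Step 1: The trace can be computed in the basis $b_\mu$.} A coefficient in $u$ of the trace is a finite sum of terms, in each of which every operator is a tensor product of one-column operators. Follow a column in the direction of the operators. It starts empty, its index drops by $n$ at each passage through $J$, and it ends by evaluation at $\pi=0$ in some $R_j$. So the columns form $n$ open chains and no loops.

The sum over $\pi$ is summable in $\KK$ by \S\ref{sec:trace}. It therefore equals the product, over the chains, of the composite of the one-column operators applied to the constant $1$. By Lemma \ref{lem:column}, every intermediate vector in this composite is a finite combination of functions $\bb$. Expanding in these functions gives exactly the sum over closed sequences of indices $\mu$, which is the trace in the basis $b_\mu$.

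\textbf{Step 2: The trace can be computed in the basis $\psi_\mu$.} Each cell is created by some $C_i$ and passes through finitely many operators before it is deleted. By boundedness, only finitely many closed sequences of indices contribute at each order in $u$. This stays true when we insert the matrix of the change of basis and its inverse between any two operators. So the usual invariance of the trace applies.

\textbf{Step 3: Only dominant indices contribute.} By Lemma \ref{lem:NS5}, the cells of a row are created together, with $\mu=0$. The matrices $C_i$ and $J$ do not change the entries on existing cells. By Lemma \ref{lem:dominant}, the other matrices preserve the inequality for each adjacent pair. Hence all indices of a contributing sequence are dominant.

\textbf{Step 4: The scalar factor.} We may now rescale to the basis $\tilde\psi_\mu$. Multiplying the matrices in the order in which the operators act gives
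\[
\Phi_fV_f[\sh]=\omega\,\Tr\big(C^!_1\phi(h'_1)\cdots C^!_n\phi(h'_n)\;J^!\;\phi(h_m)R^!_m\cdots\phi(h_1)R^!_1\,\phi(h_0)\big)=\omega\,V^!_{f^!}[\sh^!].
\]
Here $\omega=\prod\omega_i$ is independent of $a$ and $\sh$. Exchanging $X$ and $X^!$ gives $\Phi^!_{f^!}V^!_{f^!}[1]=\omega^!\,V_f[1]$, with $\omega^!$ independent of $z$. The series $V_f[1]$, $V^!_{f^!}[1]$, $\Phi_f$ and $\Phi^!_{f^!}$ are power series with constant term $1$, and hence so are $\omega$ and $\omega^!$. We obtain $\Phi_f\Phi^!_{f^!}=\omega\,\omega^!$. Setting $u=0$ gives $\omega=\Phi^!_{f^!}$. \qed

\section{Elliptic stable envelopes and pole subtraction}\label{sec:stab}

\subsection{Stable envelopes}

A common rescaling of the $a_j$ acts trivially on $X$, and we divide $\At$ by it. For Corollary \ref{cor:desc} we need arbitrary chambers. By a \emph{chart} we mean a basis $u_1,\dots,u_n$ of characters of $\At$ such that each ratio $a_j/a_{j'}$ in \eqref{eq:factors} or in \eqref{eq:pol} is a monomial in $u$ or the inverse of one. The coordinates used so far form the standard chart.

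Fix any chart, and use it to define $\cN_g$, $\Phi_g$ and expansions in $u$. Choose a cocharacter $\sigma$ with $\br{\sigma,u_j}>0$ for all $j$. Attracting sets are taken for $\sigma(c)$ as $c\to\infty$. The conormal weights to the attracting manifold of $g$ are then $\hbar\cN_g^\vee$.

The function $\vartheta$ of \S\ref{sec:geom} defines, through its factors of automorphy, a line bundle on the equivariant elliptic cohomology of $X$. By \eqref{eq:pol}, it is the Thom bundle of a polarization twisted by a degree zero bundle that depends on $Q$. So it is attractive in the sense of \cite{OkInd}.

We use the following result of \cite{AO,OkInd}. Away from resonant values of $Q$, there is a unique section $\Stab(f)$ of this bundle, twisted by a bundle from the base, which is supported on the full attracting set of $f$ and restricts to $\theta(t\cN_f)$ at $f$. It is meromorphic in $Q$. Its restriction to $g$ is a holomorphic function on $\At$ with the automorphy of $\theta(t\cN_f)\,\vartheta|_g/\vartheta|_f$.

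It follows that $\MS_{gf}=\Stab(f)|_g/\theta(t\cN_g)$ is unitriangular, and that
\begin{equation}\label{eq:quasi}
\MS_{gf}(\sigma(q)a)=c_{gf}\prod_iQ_i^{k_i}\cdot\MS_{gf}(a),\qquad k_i=\br{\sigma,\ \det\xi_i|_g\,/\det\xi_i|_f},
\end{equation}
where $c_{gf}$ is independent of $a$ and $Q$. If $g\ne f$ lies in the full attracting set of $f$, then $\sum k_i>0$, because $\bigotimes\det\xi_i$ is ample. In particular, generic $Q$ is not resonant.

\subsection{Pole subtraction with insertions}

\begin{proposition}\label{prop:poles}
For generic small $Q$, the function $F_f[\sh]=\sum_g\MS_{gf}\Phi_gV_g[\sh]$ is given near $u=0$ by a convergent Laurent series $\sum_eF_e(z)u^e$ with exponents bounded below. Each $F_e$ is meromorphic for small nonzero $Q$. It is the analytic continuation of the coefficient of $u^e$ in the formal expansion of $\Phi_fV_f[\sh]$, and this coefficient converges near $Q=0$.
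\end{proposition}

\begin{proof}
Fix homogeneous generators of $\C[X_0]$. Choose $\sigma$ so that it pairs nontrivially with each of their nontrivial $\At$-weights. Let
\[
U=\{\sigma(c)a:\ 0<|c|<\epsilon,\ \tfrac12<|u_j(a)|<2\}.
\]
This is a connected Reinhardt domain. We first show that $F_f[\sh]$ has no poles in $U$, for a small $\epsilon$ independent of $Q$.

\textbf{Step 1: Grouping the paths.} By \eqref{eq:weight}, a path $\pi$ at $g$ contributes
\begin{equation}\label{eq:term}
\frac{\Stab(f)|_g\ \vartheta[\pi]\ \tau_\pi}{\Eu(\cT_\pi)}
\end{equation}
to $F_f[\sh]$. Fix $a^0\in U$. The \emph{type} of a path is the collection, over all sites, of the multisets $\{q^{\pi_\alpha}x_\alpha(a^0)\}$. Finitely many paths have a given type.

It suffices to show that the sum of \eqref{eq:term} over each type is regular at $a^0$. Indeed, the possible poles form a locally finite union of divisors, and the series converges locally uniformly away from them. At a generic point of such a divisor, the maximum principle on transversal discs then shows that the sum over types is regular. Hartogs' theorem handles the other points.

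\textbf{Step 2: A moduli space for each type.} Choose one path of the given type. Let $\mathsf s$ act on each $W((v))$ by the diagonal matrix $x(a^0)$ together with $v\mapsto q^{-1}v$. Let it act on characters of $\Tt$ through $(a^0,\hbar)$. Consider the collections of $\mathsf s$-invariant lattices, one for each site, that satisfy the inclusions in (b) of \S\ref{sec:geom} and have the prescribed eigenvalues on $L/vL$. They form a smooth projective variety $\mathfrak F$, which is a tower of Grassmannian bundles over a product of flag varieties.

Over $\mathfrak F$ take the $\mathsf s$-invariant five-brane maps that satisfy (a). For each $Y$-letter take also an $\mathsf s$-invariant element $\mathsf B\in\hbar^{-1}\mathfrak p$. Impose the equations of the D5 branes and one moment map equation at each site. Invariant maps are Laurent polynomials in $v$, and we require their value at $v=1$ to be stable. Let $\cM$ be the quotient by the centralizer of $\mathsf s$ in the loop group. This is a finite-dimensional reductive group, and it acts freely.

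Let $\Tt'\subset\Tt$ be the common kernel of the characters whose value at $(a^0,\hbar)$ lies in $q^\Z$. Evaluation at $v=1$ maps $\cM$ to $X^{\Tt'}$. This map is proper, because $\cM$ is closed in an $\mathfrak F$-bundle over a union of components of $X^{\Tt'}$. To see that (a) is a closed condition, note that it asks a map from $\C^\times$ to extend over $v=0$, with values in the affine variety of data of a five-brane.

The space $\cM$ is the zero locus of a section of a vector bundle on a smooth space, so it has a virtual class. Its virtual tangent bundle is the $\mathsf s$-invariant part of
\[
(\text{five-brane maps})-(\text{D5 equations})-\sum_{\text{sites}}(1+\hbar^{-1})\End L+\sum_{Y\text{-letters}}\big(\End L_\ins+\End L_\out-\mathfrak p+\hbar^{-1}\mathfrak p\big).
\]
By \S\ref{sec:geom}, the $\Tt$-fixed points of $\cM$ are the paths of the given type. They are reduced, since they are isolated fixed points of the smooth $\mathfrak F$-bundle. Each site is the input of exactly one five-brane or $Y$-letter, so the displayed character restricts to $\cT_\pi$. Thus $\Eu(\cT_\pi)$ is the Euler class of $T^{\mathrm{vir}}\cM$ times the restriction of an invertible characteristic class that is analytic at $a^0$.

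Near the image of $(a^0,\hbar)$, the equivariant elliptic cohomology of $X$ is by construction the equivariant cohomology of $X^{\Tt'}$ with analytic coefficients \cite{AO}. Pull $\Stab(f)$ back to $\cM$. Trivialize each factor of $\vartheta$ by lifting its Chern roots to $\C^\times$, using the bundles $L/vL$ at the adjacent sites. This gives an analytic class with restrictions $\Stab(f)|_g\,\vartheta[\pi]$. The factor $\tau_\pi$ is also the restriction of an analytic characteristic class. So the sum of \eqref{eq:term} over the type is the virtual localization formula \cite{GP} for the integral of an analytic class over $[\cM]^{\mathrm{vir}}$. It is regular at $a^0$ provided that this class has compact support.

\textbf{Step 3: The support is compact.} Consider a generator of $\C[X_0]$ of weight $\chi\hbar^l$, where $\chi$ is a nontrivial character of $\At$. If $\br{\sigma,\chi}<0$, it vanishes on all attracting sets.

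Suppose that $\br{\sigma,\chi}>0$. On $\mathsf s$-invariant data the generator is a multiple of $v^k$, where $\chi(a^0)\hbar^lq^k=1$. The lattices on one D3 brane differ by a bounded number of modifications. Hence $k\ge-k_0$, where $k_0$ depends only on $\sh$ and the generator. For small $\epsilon$ these two conditions are incompatible, so the generator vanishes on $\cM$.

The support therefore maps into $X_0^\At$. The image of $X$ meets $X_0^\At$ in a finite set, since each nonempty fiber over $X_0^\At$ is projective and contains a fixed point. So the support is compact, and $F_f[\sh]$ is holomorphic on $U$.

\textbf{Step 4: The Laurent coefficients.} Let $\Sigma$ be a compact torus $\{|u_j|=\rho_j\}$ with generic radii near $1$, and put $\Sigma_k=\sigma(q^k)\Sigma$. For all large $k$, the coefficient $F_e$ is the average of $u^{-e}F_f[\sh]$ over $\Sigma_k$. In particular it is meromorphic in $Q$.

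Let $\delta<|Q_i|<2\delta$ for all $i$. Below, $C$ and $C'$ denote constants independent of $k$, $\pi$ and $\delta$; they may depend on $e$. Since the radii are generic, $\Phi_g$ and the factors \eqref{eq:factors} are uniformly bounded on all the $\Sigma_k$. So the term of $\pi$ in $u^{-e}\Phi_gV_g[\sh]$ is $O(C^k(C\delta)^{\|\pi\|})$ on $\Sigma_k$.

For $g\ne f$, formula \eqref{eq:quasi} gives $\MS_{gf}=O((C\delta)^k)$ on $\Sigma_k$. For small $\delta$, the contribution of $g$ to the average therefore tends to zero as $k\to\infty$.

Let $g=f$. If $k\ge C'\max(\|\pi\|,1)$, the term of $\pi$ has no poles in the polydisc bounded by $\Sigma_k$, apart from the coordinate hyperplanes. Its average then equals its formal coefficient. Taking the least such $k$ shows that the series of formal coefficients converges for small $Q$. The other paths contribute
\[
O\Big(C^k\sum_{\|\pi\|>k/C'}(C\delta)^{\|\pi\|}\Big),
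\]
which tends to zero for small $\delta$. Thus $F_e$ equals the formal coefficient on a nonempty open set of $Q$, and so it is its analytic continuation.

In particular, $F_e=0$ unless $e$ lies in a fixed translate of $\Z_{\ge0}^n$. The Laurent series converges on $U$, and hence on a polydisc with the coordinate hyperplanes removed.
\end{proof}

\section{Mirror symmetry}\label{sec:mirror}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use the standard chart. The left side is a Laurent series in $u$, and each coefficient is $\Phi^!_{f^!}$ times a rational function of $z$. By Theorem \ref{thm:formal}, the expansion of this coefficient at $Q=0$ is the corresponding coefficient of $\Phi_fV_f[\sh]$. By Proposition \ref{prop:poles}, it therefore equals $F_e$. So both sides have the same convergent Laurent series in $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:desc}]
The characters of $\xi_0,\dots,\xi_m$ determine a fixed point. So there are descendants $\tau_k$, indexed by the fixed points, for which the matrix $(\tau_k|_g)$ is generically invertible. Then so is $(V_g[\tau_k])$. For an insertion $\sh$, define meromorphic functions $\lambda_k(a,z)$ by
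\[
V_g[\sh]=\sum_k\lambda_k\,V_g[\tau_k]\qquad\text{for all }g.
\]
We must show that they are rational. We may assume that all insertions are homogeneous in $x$ and in $Y$, so that the overall scales of $a$ and $z$ enter only through monomials.

Fix a generic small $Q$. Choose a smooth projective toric compactification of $\At$ whose maximal cones give charts. In each chart, $F_f[\sh]=\sum_k\lambda_kF_f[\tau_k]$, and the matrix $(F_f[\tau_k])$ is generically invertible. By Proposition \ref{prop:poles}, $\lambda_k$ is meromorphic near the origin of each chart. Every boundary divisor contains such an origin. By Levi's extension theorem \cite{Siu}, a meromorphic function extends across an irreducible hypersurface once it extends near one of its points. So $\lambda_k$ is meromorphic on the compactification, and hence rational in $a$.

By Theorem \ref{thm:main}, we also have $V^!_{f^!}[\sh^!]=\sum_k\lambda_kV^!_{f^!}[\tau_k^!]$, with a generically invertible matrix on the right. Apply the previous paragraph to the insertions $\sh^!$ and $\tau_k^!$ of $X^!$. Cramer's rule then shows that $\lambda_k$ is rational in $z$ for generic small $u$. A holomorphic function on a polydisc that is separately rational is rational \cite[Ch.~IX]{BM}. This proves the first assertion.

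For the second, apply the first assertion to the insertion $\tau^!$ of $X^!$, and use Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Two examples}

\subsection{A descendant on $T^*\mathbb P^1$}

Take $m=n=2$, all $r_i=c_j=1$, and $\rk\xi_0=2$. Write $u=u_1$ and $Q=Q_1$. The fixed point $f=\{(1,2),(2,1)\}$ is minimal, so the sum in Theorem \ref{thm:main} has one term. Insert $x^k$ on $\xi_1$. Its mirror is $Y^k$ on $\eta^!_1$. Formula \eqref{eq:V} gives
\begin{align*}
\Phi_fV_f[x^k]&=a_1^k\,\frac{\Phi(qu)}{\Phi(\hbar u)}\sum_{d\ge0}\frac{(\hbar)_d(\hbar u)_d}{(q)_d(qu)_d}\,(tq^kQ)^d,\\
\Phi^!_{f^!}V^!_{f^!}[Y^k]&=a_1^k\,\frac{\Phi(qQ)}{\Phi(tQ)}\sum_{d\ge0}\frac{(t)_d(tQ)_{d+k}}{(q)_d(qQ)_{d+k}}\,(\hbar u)^d.
\end{align*}
Their equality is Heine's transformation of ${}_2\phi_1$.

\subsection{A mixed insertion in affine type}

Take $m=n=1$, $r_1=c_1=1$ and $\rk\xi_0=2$. Then $X=\C^2$, and its fixed point is $f=\{(1,2),(2,1)\}$. Let $h_0=1$, $h_1=x^k$ and $h'_1=Y^l$. The $q$-binomial theorem sums \eqref{eq:V} to
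\[
\Phi_fV_f[\sh]=a_1^kz_1^l\ \frac{\Phi(q^{l+1}u)}{\Phi(\hbar q^lu)}\ \frac{\Phi(q^{k+1}Q)}{\Phi(tq^kQ)}.
\]
The insertion $\sh^!$ has $k$ and $l$ exchanged. The formula is invariant under this exchange combined with $(a,u,t)\leftrightarrow(z,Q,\hbar)$.

\begin{thebibliography}{99}

\bibitem{AO} M. Aganagic and A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021), 79--133.

\bibitem{AG} B. Assel and J. Gomis, \emph{Mirror symmetry and loop operators}, arXiv:1506.01718.

\bibitem{BM} S. Bochner and W. T. Martin, \emph{Several Complex Variables}, Princeton University Press, 1948.

\bibitem{BD} T. M. Botta and H. Dinkins, \emph{Vertex functions for bow varieties and their mirror symmetry}, arXiv preprint, July 2025.

\bibitem{BR} T. M. Botta and R. Rim\'anyi, \emph{Bow varieties: stable envelopes and their 3d mirror symmetry}, arXiv:2308.07300.

\bibitem{Ch} I. Cherednik, \emph{Macdonald's evaluation conjectures and difference Fourier transform}, Invent. Math. 122 (1995), 119--145.

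\bibitem{CHM} R. Comi, C. Hwang and F. Marino, \emph{Algorithmic dualization of unitary circular quivers}, arXiv:2607.01327.

\bibitem{D} H. Dinkins, \emph{3d mirror symmetry of the cotangent bundle of the full flag variety}, Lett. Math. Phys. 112 (2022), article 100.

\bibitem{DJ} H. Dinkins and J. Jang, \emph{Vertex functions of type $D$ Nakajima quiver varieties}, arXiv:2502.13937.

\bibitem{DKK} H. Dinkins, I. Karpov and V. Krylov, \emph{The quantum Hikita conjecture via quasimaps}, arXiv:2608.16746.

\bibitem{DS} H. Dinkins and A. Smirnov, \emph{Capped vertex with descendants for zero dimensional $A_\infty$ quiver varieties}, arXiv:2005.12980.

\bibitem{GW} D. Gaiotto and E. Witten, \emph{$S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009), 721--896.

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999), 487--518.

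\bibitem{GR} \'A. Gyenge and R. Rim\'anyi, \emph{Fixed point counts and motivic invariants of bow varieties of affine type $A$}, arXiv:2409.03859.

\bibitem{HPS} C. Hwang, S. Pasquetti and M. Sacchi, \emph{Rethinking mirror symmetry as a local duality on fields}, arXiv:2110.11362.

\bibitem{LR} J. Lyu and R. Rim\'anyi, \emph{Goresky--MacPherson duality for bow varieties of affine type $A$}, arXiv:2611.37714.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Nak} H. Nakajima, \emph{Towards geometric Satake correspondence for Kac--Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$}, arXiv:1810.04293.

\bibitem{NT} H. Nakajima and Y. Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math. 23 (2017), 2553--2633.

\bibitem{NS} M. Noumi and J. Shiraishi, \emph{A direct approach to the bispectral problem for the Ruijsenaars--Macdonald $q$-difference operators}, arXiv:1206.5364.

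\bibitem{OkLec} A. Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. 24, Amer. Math. Soc., 2017.

\bibitem{OkInd} A. Okounkov, \emph{Inductive construction of stable envelopes}, arXiv:2007.09094.

\bibitem{OkNA} A. Okounkov, \emph{Nonabelian stable envelopes, vertex functions with descendents, and integral solutions of $q$-difference equations}, arXiv:2010.13217.

\bibitem{RS} R. Rim\'anyi and Y. Shou, \emph{Bow varieties---geometry, combinatorics, characteristic classes}, arXiv:2012.07814.

\bibitem{Siu} Y.-T. Siu, \emph{Techniques of Extension of Analytic Objects}, Marcel Dekker, 1974.

\bibitem{Sm} A. Smirnov, \emph{Rationality of capped descendent vertex in $K$-theory}, arXiv:1612.01048.

\bibitem{SZ} A. Smirnov and Z. Zhou, \emph{3d mirror symmetry and quantum $K$-theory of hypertoric varieties}, arXiv:2006.00118.

\bibitem{W} B. J. Wuebben, \emph{Circle exchange for stable pairs on balanced local curves}, arXiv:2612.13019.

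\bibitem{Zhu} T. Zhu, \emph{Rationality of the $K$-theoretical capped vertex function for Nakajima quiver varieties}, arXiv:2411.17665.

\bibitem{Line} \emph{$SL(2,\mathbb Z)$ dualization algorithm for line defects}, arXiv:2612.25313.

\end{thebibliography}

\end{document}
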